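\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{question}{Question}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\newcommand\X{\mathcal X}
\newcommand\hX{\widehat{\mathcal X}}
\newcommand\A{\mathcal A}
\newcommand\D{\mathcal D}
\newcommand\E{\mathcal E}
\newcommand\I{\mathcal I}
\newcommand\U{\mathcal U}
\newcommand\V{\mathcal V}
\newcommand\W{\mathcal W}
\newcommand\Z{{\mathbf Z}}
\newcommand\dsym{d_{\mathrm{sym}}}
\newcommand\from{\colon}

\title{A Quadratic Isoperimetric Inequality for Outer Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Culler--Vogtmann outer space $\X_r$, with the symmetrized Lipschitz metric, satisfies a quadratic isoperimetric inequality in every rank $r$. The exponent is optimal for $r\ge3$. Thus loops in outer space can be filled as efficiently as loops in a symmetric space or in Teichm\"uller space, although the spine of outer space has exponential Dehn function. The proof uses fold paths whose folds are performed in an order fixed in advance, together with an induction over the thin parts of outer space.
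\end{abstract}

\tableofcontents

\section{Introduction}

The action of $\Out(F_r)$ on outer space $\X_r$ is modelled on the actions of arithmetic groups on symmetric spaces and of mapping class groups on Teichm\"uller spaces. In both models the space has features of nonpositive curvature. One of the most basic is the quadratic isoperimetric inequality: a loop of length $n$ bounds a disc of area $O(n^2)$. In a symmetric space one obtains the disc by joining each point of the loop to a base point by a geodesic. For the Teichm\"uller metric the inequality is a theorem of Bowditch \cite{Bow}.

In outer space the role of geodesics is played by fold paths, and these are far from unique. Handel and Mosher \cite{HM} showed that a nongeometric, fully irreducible outer automorphism has in general a whole bundle of fold lines in place of an axis. Fold paths were later recognized as geodesics of the Lipschitz metric \cite{FM}, and axes were shown to be strongly contracting \cite{AK}. Away from such axes, however, two fold paths with the same endpoints can be far apart. Moreover, for $r\ge3$ the spine of $\X_r$ has exponential Dehn function \cite{HV,BV1,HM2,BV2}, so efficient fillings cannot stay in the thick part.

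We show that efficient fillings exist once the thin part is allowed. The reason that it can help is visible in the automorphism $c\mapsto cw$, where $w$ is a long word in the other generators. To realize it by a path of graphs, one slides an end of the petal $c$ along $w$. In the thick part this path has length about $|w|$. If one first shrinks the other petals by the factor $|w|$, then slides, and then restores the petals, the length is about $\log|w|$.

\subsection{The metric and the filling problem.}

Let $\hX_r$ be unprojectivized outer space, the space of free, minimal, simplicial metric $F_r$-trees. Write $\ell_T$ for the translation length function of $T$. The \emph{symmetrized Lipschitz metric} on $\X_r$ is
$$\dsym(S,T)=\log\sup_\gamma\frac{\ell_T(\gamma)}{\ell_S(\gamma)}+\log\sup_\gamma\frac{\ell_S(\gamma)}{\ell_T(\gamma)},$$
and on $\hX_r$ we use $d(S,T)=\sup_\gamma\bigl|\log \ell_S(\gamma)-\log\ell_T(\gamma)\bigr|$. Both are quasi-isometric to geodesic metrics, by Lemma~\ref{LemmaPotential}.

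Area is measured in the usual coarse way. A \emph{$\lambda$-path of length $n$} is a sequence $x_0,\dots,x_n$ whose consecutive points are at distance at most $\lambda$. It is a \emph{$\lambda$-loop} if $x_n=x_0$. Given $\mu$, form the graph in which any two points at distance at most $\mu$ are joined by an edge. A loop $c$ \emph{reduces to} loops $c_1,\dots,c_k$ with \emph{area} $A$ and \emph{mesh} $\mu$ if $c$ is homotopic in this graph to a product of conjugates of at most $A$ triangles and of the loops $c_j^{\pm1}$, each used at most once. In other words, $c$ bounds a triangulated disc with holes $c_j$. When $k=0$ we say that $c$ is \emph{filled}. The reduction takes place \emph{inside} a subset if all the vertices used lie in that subset.

\subsection{The main theorems.}

\begin{theorem}\label{TheoremQuadratic}
For each $r\ge2$ there is a constant $C$ such that every $1$-loop of length $n$ in $(\X_r,\dsym)$ can be filled with area $Cn^2$ and mesh $C$, inside its $Cn$-neighborhood. For $r\ge3$ no subquadratic bound holds, with any mesh.
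\end{theorem}

The same bound holds in terms of the asymmetric Lipschitz length of a closed path, because that length is comparable to the symmetrized one \cite{AB}.

We do not fill a loop all at once. We fill most of it, leaving holes that are short enough for the process to be repeated. Say that a subset $\Omega\subset\hX_r$ is \emph{shrinkable} if for all $\lambda\ge1$ and $\epsilon>0$ there is a constant $C$ with the following property:
\begin{itemize}
\item[] Every $\lambda$-loop of length $n$ in $\Omega$ reduces, with area $Cn^2$ and mesh $C$, inside its $Cn$-neighborhood in $\hX_r$, to $1$-loops whose lengths $n_j$ satisfy $\sum n_j^2\le\epsilon n^2$.
\end{itemize}
Each proper free factor system $\A$ has a \emph{thin part} $\D(\A)\subset\hX_r$. It consists of the graphs in which $\A$ is small compared to every loop that $\A$ does not carry; see Section~\ref{SectionThin}. For the empty system, $\D(\emptyset)=\hX_r$.

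\begin{theorem}\label{TheoremShrinkable}
For every proper free factor system $\A$ of $F_r$, the thin part $\D(\A)$ is shrinkable. In particular $\hX_r$ is shrinkable.
\end{theorem}

\subsection{Relations to earlier work.}

Hatcher and Vogtmann \cite{HV} proved the exponential upper bound for the Dehn function of $\Out(F_r)$, using Hatcher's surgery paths \cite{Hat}. The matching lower bound is due to Bridson and Vogtmann \cite{BV1} for $r=3$, and to Handel and Mosher \cite{HM2} for $r\ge4$; see also \cite{BV2}. We know of no published subexponential bound for outer space itself.

Our starting point is the properness argument in Section~6.3 of \cite{HM}. It follows the preimages of one long edge along a fold sequence, and cuts the sequence into boundedly many pieces whose folds take place in proper subgraphs. We apply this idea to two fold paths at once. Making neighboring paths compatible, by fixing the order of the moves in terms of a base point, is an idea from Mosher's automatic structure on mapping class groups \cite{Mos}. The trees along our paths are versions of the geometric approximations of Levitt and Paulin \cite{LP}.

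The potential $\tau$ of Section~\ref{SectionPotential} is that of Algom-Kfir and Bestvina \cite{AB}. Lemma~\ref{LemmaRealize} is a metric form of Puder's description of free factors by identifications of vertices \cite{Pud}. The induction over thin parts resembles the induction over parabolic subgroups in Young's work on $\mathrm{SL}_n(\Z)$ \cite{You}.

\subsection{Contents and proofs.}

\paragraph{Section \ref{SectionPrelim}, Preliminaries.} We recall the Lipschitz metric and free factor systems, and bound the lengths of fold paths.

\paragraph{Section \ref{SectionThin}, Thin parts.} Far enough inside $\D(\A)$, the geometry of $\A$ can be changed independently of the rest of the graph. Proposition~\ref{PropProduct} uses this to reduce a loop in $\D(\A)$ to one along which the geometry of $\A$ is constant.

\paragraph{Section \ref{SectionOrdered}, Ordered fold paths.} We join a base point to each tree by a particular fold path. The paths to two nearby trees need not stay close in $\hX_r$. Proposition~\ref{PropCommon} shows that they nevertheless have edges in common until their volumes are nearly as small as the volumes of their endpoints.

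\paragraph{Section \ref{SectionStrips}, Filling strips.} We cut the strip between two such paths in two. Where the paths have common edges, stretching those edges either brings the paths together or pushes both into a thin part of larger complexity. On the remaining piece all very short loops are carried by one proper free factor system, and we cone the piece off in the thin part of that system. Only a bounded number of small holes are left. The outcome is Proposition~\ref{PropStrips}.

\begin{proof}[The Proof of Theorem \ref{TheoremShrinkable}]
We use induction on $r$ and, for fixed $r$, downward induction on $\A$ in the partial order on free factor systems. There are finitely many $\Out(F_r)$-orbits of systems, so the constants supplied by the induction are uniform. By Proposition~\ref{PropProduct} it suffices to treat loops in $\D(\A)$ along which the restriction to $\A$ is constant. Proposition~\ref{PropStrips} does this.
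\end{proof}

\begin{proof}[The Proof of Theorem \ref{TheoremQuadratic}]
Apply Theorem~\ref{TheoremShrinkable} to $\hX_r$ with $\lambda=1$ and $\epsilon=1/2$, obtaining $C$. The holes have lengths $n_j\le n/\sqrt2$. By induction on $n$, a $1$-loop of length $n$ is filled with mesh $C$ and area at most $Cn^2+\sum 2Cn_j^2\le 2Cn^2$, inside its $4Cn$-neighborhood. The projection $\hX_r\to\X_r$ is $2$-Lipschitz. It has a $1$-Lipschitz section, given by normalizing the length of one conjugacy class. The upper bound follows.

For the lower bound let $a,b,c$ be three elements of a basis. The map
$$T\mapsto\Bigl(\log\frac{\ell_T(a)}{\ell_T(c)},\ \log\frac{\ell_T(b)}{\ell_T(c)}\Bigr)$$
is Lipschitz, and it sends the rose with petal lengths $e^s,e^t,1,\dots,1$ to $(s,t)$. The boundary of a square of side $m$ thus lifts to a $1$-loop of length $O(m)$. Any filling of mesh $\mu$ maps to a covering of the square by triangles of diameter $O(\mu)$. Its area is therefore at least a constant times $m^2/\mu^2$.
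\end{proof}

\subsection{Problems and questions}

Our argument concerns loops only, and our paths depend on a base point and on an ordering. Two stronger forms of nonpositive curvature are left open.

\begin{question} Does every $k$-cycle of volume $v$ in $\X_r$ bound a chain of volume $O(v^{1+1/k})$?
\end{question}

\begin{question} Is there an $\Out(F_r)$-equivariant choice of quasigeodesics in $\X_r$ such that paths with nearby endpoints fellow travel?
\end{question}

\section{Preliminaries}\label{SectionPrelim}

Write $F=F_r$. We pass freely between a tree $T$ and the marked graph $T/F$, and we identify the ends of $T$ with $\partial F$. The total length of $T/F$ is $\vol T$. The \emph{closed cone} of $T$ is the set of points of $\hX_r$ obtained by changing the edge lengths, with length zero allowed on a forest.

Constants in the notation $O(\cdot)$ depend only on $r$ and, when a $\lambda$-loop has been given, on $\lambda$. They never depend on $\epsilon$.

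\subsection{Lipschitz maps}

A \emph{candidate} in a graph is a loop that traces an embedded circle, figure eight, or barbell. It crosses each edge at most twice. We use two standard results.
\begin{description}
\item[Candidates \cite{FM,AK}:] The supremum of $\ell_T(\gamma)/\ell_S(\gamma)$ is attained on a candidate of $S$. It equals the least Lipschitz constant of an equivariant map $S\to T$.
\item[Bounded cancellation {\cite[Lemma 3.1]{BFH1}}:] If $\phi\from S\to T$ is equivariant and $K$-Lipschitz, then $\phi([p,q])$ lies within distance $K\vol S$ of $[\phi p,\phi q]$.
\end{description}
Equivariant maps to minimal trees are onto, so $\log\vol$ is $1$-Lipschitz on $\hX_r$.

\subsection{Free factor systems}

A \emph{free factor system} is a set $\V=\{[V_1],\dots,[V_k]\}$ of conjugacy classes of nontrivial subgroups with $F=V_1*\dots*V_k*W$. We allow $k=0$ and $W=1$. The system is \emph{proper} if it is not $\{[F]\}$, and it \emph{carries} the conjugates of elements of the $V_i$. Write $\V\le\V'$ if each group of $\V$ is conjugate into a group of $\V'$. A strictly increasing sequence of systems has at most $2r$ terms. Every set of conjugacy classes is carried by a unique smallest system. For these facts see \cite[Section 2.6]{BFH2}. The noncontractible components of a subgraph $H$ of a marked graph define a system $\V(H)$.

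Let $T|\V$ be the collection of minimal subtrees of the $V_i$ in $T$, or the disjoint union of their quotient graphs. For proper $\V$, let $\sys_\V T$ be the least length of a nontrivial class not carried by $\V$. The logarithms of $\sys_\V T$ and, for $\V\ne\emptyset$, of $\vol(T|\V)$ are $1$-Lipschitz functions of $T$.

Let $\V_\eta(T)$ be the smallest system that carries all classes of length at most $\eta$. It is proper if $\eta<\vol T/3r$, because these classes then miss the longest edge. For every subgraph $H$,
\begin{equation}\label{EqSubgraph}
\V(H)\le\V_{4\vol H}(T).
\end{equation}
Indeed, each component of $H$ has a basis of based loops of length at most $2\vol H$. These loops and their pairwise products are elliptic in a free splitting whose vertex groups form $\V_{4\vol H}(T)$. By Serre's lemma they have a common fixed point.

\subsection{Descending paths}\label{SectionPotential}

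Write $S\ge T$ if $\ell_S\ge\ell_T$, or equivalently if there is a $1$-Lipschitz equivariant map $S\to T$. A continuous path $S_t$ in $\hX_r$ is \emph{descending} if $S_s\ge S_t$ for $s\le t$. Fold paths are descending. If $S\ge T$ then there is a descending path from $S$ to $T$ made of finitely many linear segments in closed cones. To construct it, shrink the edges of $S$ until a straightened $1$-Lipschitz map is isometric on edges, and then perform Stallings folds \cite{Sta}.

Let $\alpha$ range over the nonzero elements of $H_1(F';\Z/2)$, for all subgroups $F'$ of index at most two in $F$. Let $N$ be the number of such $\alpha$. Each $\alpha$ is represented by a unique mod~2 cycle in $T/F'$, which is an edge-disjoint union of embedded circles. Call its length $\ell_\alpha(T)$, and put
$$\tau(T)=\sum_\alpha\log\ell_\alpha(T).$$
A $K$-Lipschitz map $S\to T$ gives $\ell_\alpha(T)\le K\ell_\alpha(S)$, so $\tau$ is $N$-Lipschitz.

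\begin{lemma}\label{LemmaPotential}\quad
\begin{enumerate}
\item If $S\ge T$ then $d(S,T)\le\tau(S)-\tau(T)$.
\item A descending path from $S$ to $T$ can be cut into $O(d(S,T)+1)$ pieces of diameter at most $1$. Any two points $S,T\in\hX_r$ are joined by a $1$-path of length $O(d(S,T)+1)$.
\item If $S\ge T$ and $S|\V=T|\V$ for a proper system $\V$, then $d(S,T)\le N\max\bigl\{0,\log(2\vol S/\sys_\V T)\bigr\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the triangle inequality and continuity we may assume that $S$ and $T$ are two metrics on the same graph. The distance $d(S,T)$ is realized by a candidate $\gamma$. A figure eight or a barbell lifts to an embedded circle in a double cover that unwraps both of its circles. So in every case $\ell(\gamma)=\ell_\alpha$ for some $\alpha$, in both metrics. All other terms of $\tau(S)-\tau(T)$ are nonnegative.

(2) Cut the path each time that $\tau$ has dropped by $1$. For the second statement, rescale $S$ until $S\ge T$ and then descend.

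(3) Suppose that all circles of the cycle $\alpha$ in $T/F'$ are carried by $\V$. They have the same lengths in $S$, so $\ell_\alpha(S)\le\ell_\alpha(T)$. For any other $\alpha$ we have $\ell_\alpha(T)\ge\sys_\V T$ and $\ell_\alpha(S)\le2\vol S$. Now apply~(1).
\end{proof}

We regard a descending path as a $1$-path by sampling it as in~(2). Adding a sample point costs one triangle. If two paths stay at distance $O(1)$ under some monotone matching, the strip between them has mesh $O(1)$ and area bounded by the sum of their lengths.

\begin{lemma}\label{LemmaCone}
A $\lambda$-loop of length $m$ that lies in the closed cone of $R$, within distance $D\ge1$ of $R$, can be filled with area $O(mD)$ and mesh $O(1)$, within distance $O(D)$ of $R$.
\end{lemma}

\begin{proof}
Length functions are linear on the cone. Replace each $\ell_T$ by $\ell_T+e^j\ell_R$, for the integers $j$ with $|j|\le\lceil D\rceil$. For fixed $j$ this does not increase distances, and changing $j$ by one moves points by at most $1$. The first of these loops is within distance $1$ of the given loop. The last is within distance $1$ of a single point.
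\end{proof}

\section{Thin parts}\label{SectionThin}

For a proper free factor system $\V$ define
$$\D(\V)=\{T\in\hX_r : \sys_\V T>8\vol(T|\V)\}.$$
If $T\in\D(\V)$, $S\ge T$ and $S|\V=T|\V$, then $S\in\D(\V)$.

\subsection{Recognizing thin parts}

\begin{lemma}\label{LemmaThin}
Let $\V$ be proper.
\begin{enumerate}
\item If $T\in\D(\V)$, then $T|\V$ embeds as a subgraph $H$ of $T/F$. Every loop not carried by $\V$ spends length at least $\vol H$ outside $H$.
\item If $\D(\V)\cap\D(\V')\ne\emptyset$, then $\V\le\V'$ or $\V'\le\V$.
\item If $\V_\eta(T)=\V_{\eta'}(T)=\V$ with $\eta'\ge50r\eta$, then $\vol(T|\V)\le3r\eta$ and $\sys_\V T>\eta'$. In particular $\sys_\V T\ge16\vol(T|\V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v=\vol(T|\V)$ and let $H$ be the image of $T|\V$. By \eqref{EqSubgraph}, $\V\le\V(H)\le\V_{4v}(T)\le\V$. Since $H$ is a union of loops, $H=T|\V$. If a loop $\gamma$ spends length less than $v$ outside $H$, then $\V(H\cup\gamma)\le\V_{8v}(T)\le\V$.

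(2) If $T$ lies in both and $v=\vol(T|\V)\le\vol(T|\V')$, then $\V\le\V_{4v}(T)\le\V'$.

(3) The union $H$ of the loops of length at most $\eta$ has volume at most $3r\eta$. Hence $\V\le\V(H)\le\V_{12r\eta}(T)=\V$, and $H=T|\V$. The bound on $\sys_\V T$ holds by definition.
\end{proof}

Set $\kappa=1200r^2$. We shall apply item~(3) to thresholds $\eta_j=\kappa^j\eta_0$, with the help of the following observation.

\begin{lemma}\label{LemmaIntervals}
Let $\U_j(s)$, for $0\le j\le2r$ and $s$ in a compact interval, be free factor systems that are nondecreasing in both $j$ and $s$. The interval can be cut into $O(1)$ closed subintervals, possibly degenerate, with the following property. Each lies in the closure of an interval on which $\U_j(s)=\U_{j+1}(s)=\V$, for some fixed $j$ and $\V$.
\end{lemma}

\begin{proof}
Each $\U_j$ takes at most $2r$ values. For each $s$, two consecutive terms of $\U_0(s)\le\dots\le\U_{2r}(s)$ are equal.
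\end{proof}

\subsection{Moving inside thin parts}

Let $T\in\D(\V)$, with $\V\ne\emptyset$ realized by the subgraph $H$. Let $o_T(\gamma)$ be the length that $\gamma$ spends outside $H$. For $u\ge0$ let $T^u$ be obtained by multiplying the lengths of the edges outside $H$ by $e^u$. If also $T'\in\D(\V)$, then
\begin{equation}\label{EqStretch}
d(T^u,T'^u)\le d(T,T')+\log3,\qquad o_{T'}\le3e^{d(T,T')}\,o_T .
\end{equation}
To see this, let $\gamma$ be a candidate of $T$. If $\V$ carries $\gamma$, its lengths do not change. Otherwise $\ell_T(\gamma)\le3o_T(\gamma)$ by Lemma~\ref{LemmaThin}(1). Thus $\ell_{T^u}(\gamma)\ge e^u\ell_T(\gamma)/3$, while $\ell_{T'^u}(\gamma)\le e^u\ell_{T'}(\gamma)$. This proves the first inequality, and the second follows on letting $u\to\infty$.

\begin{lemma}\label{LemmaPath}
Let $\V,\V'$ be nonempty proper systems, possibly equal. Any $T,T'\in\D(\V)\cap\D(\V')$ are joined in $\D(\V)\cap\D(\V')$ by a $1$-path of length $O(d(T,T')+1)$.
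\end{lemma}

\begin{proof}
We may assume that $\V\le\V'$, with subgraphs $H\subset H'$. In both graphs, gradually stretch the complement of $H'$ by $e^u$, and then the complement of $H$ by $e^u$. If $e^u>8$ these paths stay in both thin parts. At their ends the ratio $\sys/\vol$ is at least $e^u$ for both systems. By \eqref{EqStretch} and Lemma~\ref{LemmaPotential}(2), the two ends are joined by a $1$-path of length $O(d(T,T')+1)$, independently of $u$. Taking $u$ to be a large multiple of $d(T,T')+1$ keeps this path in both thin parts.
\end{proof}

\begin{lemma}\label{LemmaRealize}
For any $P\in\hX_r$ and any nonempty proper system $\W$, there is $Q\in\D(\W)$ such that $Q\ge P$, $Q|\W=P|\W$, and $\vol Q=O\bigl(\vol P+\vol(P|\W)\bigr)$.
\end{lemma}

\begin{proof}
We work with quotient graphs. Let $K=P|\W$, with its immersion into $P$. Since $\W$ is a free factor system, the immersion extends to a homotopy equivalence onto $P$ from a graph containing $K$. After subdivision, this map factors into edge collapses and Stallings folds, each a homotopy equivalence.

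Follow the image $K_i$ of $K$ along this factorization. A fold of two edges of $K_i$ induces a homotopy equivalence $K_i\to K_{i+1}$. Every other move either leaves $K_i$ unchanged or identifies two of its vertices. For each such identification, attach to $K$ an arc joining preimages of the two vertices, and map the arc to a point of $P$. The resulting graph maps by a homotopy equivalence onto the image of $K$ in $P$. An Euler characteristic count shows that there are fewer than $r$ new arcs.

Now attach the remaining vertices and edges of $P$, using chosen preimages of their attaching points. We obtain a graph $Q\supset K$ and a homotopy equivalence $Q\to P$, which marks $Q$. Give each of the $O(1)$ edges outside $K$ the length $9(\vol P+\vol K)$.
\end{proof}

\subsection{Making the thin subgraph constant}

If $Z$ is a possible value of $T|\A$, put
$$\D_Z=\{T\in\D(\A): T|\A=Z\}.$$
When $\A$ is empty, $\D_Z=\hX_r$.

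\begin{proposition}\label{PropProduct}
Assume Theorem~\ref{TheoremShrinkable} in ranks less than $r$, and let $\A$ be nonempty and proper. For all $\lambda,\epsilon$ there is $C$ such that every $\lambda$-loop of length $n$ in $\D(\A)$ reduces, with area $Cn^2$ and mesh $C$, inside its $Cn$-neighborhood, to the following loops: one $(\lambda+2)$-loop of length $n$ in some $\D_Z$, and $1$-loops with $\sum n_j^2\le\epsilon n^2$.
\end{proposition}

\begin{proof}
Let $(T_i)$ be the loop and put $Z_i=T_i|\A$. Then $(Z_i)$ is a $\lambda$-loop in the product $\Pi$ of the unprojectivized outer spaces of the groups of $\A$, with the maximum metric. A cyclic group contributes a line, and the other factors are shrinkable by hypothesis. A grid of area $O(n^2)$ reduces a loop in $\Pi$ to loops in the factors, so $\Pi$ is shrinkable. Fix a reduction of $(Z_i)$ with a parameter $\epsilon'$. Choose $D\ge1$, at most a constant depending on $\epsilon'$ times $n$, so that the reduction lies within distance $D$ of every $Z_i$.

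Let $W\in\Pi$ be within distance $D$ of $Z_i$. Form a marked graph $T_i[W]$ by replacing the subgraph $Z_i$ with $W$, reattaching the other edges by an $e^D$-Lipschitz map $Z_i\to W$. We take $T_i[Z_i]=T_i$. Then $e^DT_i\ge T_i[W]$.

A cycle $\alpha$ has the same part outside the subgraph in both graphs. If this part is empty then $\ell_\alpha(T_i)\le e^D\ell_\alpha(T_i[W])$. Otherwise it has length at least $\vol Z_i$, by Lemma~\ref{LemmaThin}(1), and $\ell_\alpha(T_i)\le3\ell_\alpha(T_i[W])$. Lemma~\ref{LemmaPotential}(1) now gives $d(T_i,T_i[W])=O(D)$.

Let $S=T_i[W]$ and $S'=T_{i'}[W']$, with $|i-i'|\le1$, and stretch the edges outside $W$ and $W'$ by $e^u$. Let $\gamma$ be a candidate of $S$ not carried by $\A$. Then $\ell_S(\gamma)\le o_{T_i}(\gamma)+2\vol W\le3e^Do_{T_i}(\gamma)$. Using \eqref{EqStretch} we get
$$\ell_{S'^u}(\gamma)\le e^uo_{T_{i'}}(\gamma)+\ell_{S'}(\gamma)\le\bigl(3e^{\lambda+u}+e^{O(D)}\bigr)\,o_{T_i}(\gamma).$$
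For a suitable $u=O(D)$ this is at most $4e^\lambda\ell_{S^u}(\gamma)$, and also $S^u\in\D(\A)$. Hence
\begin{equation}\label{EqProduct}
d\bigl(T_i[W]^u,\ T_{i'}[W']^u\bigr)\le\max\{\lambda+2,\ d(W,W')\}.
\end{equation}

By \eqref{EqStretch}, stretching moves $(T_i)$ to $(T_i[Z_i]^u)$ across an annulus of area $O(nu)$. By \eqref{EqProduct}, the grid of points $T_i[Z_j]^u$ reduces the latter loop to $(T_i[Z_0]^u)$ and $(T_0[Z_i]^u)$. The first of these lies in $\D_{Z_0}$. For the second, push forward the chosen reduction of $(Z_i)$ by the map $W\mapsto T_0[W]^u$. Its holes become $(\lambda+2)$-loops. Lemma~\ref{LemmaPotential}(2) turns them into $1$-loops, multiplying their lengths by $O(1)$. So it suffices to take $\epsilon'$ to be a small multiple of~$\epsilon$.
\end{proof}

\section{Ordered fold paths}\label{SectionOrdered}

Fix a proper system $\A$, possibly empty, a set $\D_Z$, and a reference tree $R\in\D_Z$. Let $\Delta$ be the closed cone of $R$.

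\subsection{The construction}

\paragraph{Maps from the reference tree.} We define an equivariant map $f_T\from R\to T$ for each $T\in\D_Z$. All choices are made equivariantly, and independently of $T$.

For a vertex $v$ outside the minimal subtrees of $\A$, choose three ends whose median in $R$ is $v$. Let $f_T(v)$ be their median in $T$. For $[V]\in\A$, choose a vertex $v_0$ in the minimal subtree of $V$ and three ends with median $v_0$. We take all three ends in $\partial V$ if $V$ is not cyclic, and two of them in $\partial V$ if $V$ is cyclic. On this subtree let $f_T$ be the $V$-equivariant isometric embedding that sends $v_0$ to the median of those ends in $T$.

Map each remaining edge monotonically onto the geodesic between the images of its endpoints. We may take $f_R$ to be the identity. Pulling back the metric of $T$ gives a point $R_T\in\Delta$, with $R_T\ge T$ and $R_T|\A=Z$.

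\paragraph{The order of the folds.} List the oriented reduced edge paths of $R$, up to translation, as $w_1,w_2,\dots$, so that each comes after its proper initial subpaths. For $t=k+s$, with $k\ge0$ an integer and $0\le s<1$, define a family $\I_t$ of segments in $R$. It consists of the translates of $w_1,\dots,w_k$, and of the translates of $w_{k+1}$ with its last edge truncated to the initial fraction $s$. Let $S_t$ be the quotient of $R_T$ by the equivalence relation generated by
\begin{equation}\label{EqRelation}
p\sim q\quad\text{if $f_T(p)=f_T(q)$ and $p,q$ lie in a common member of $\I_t$.}
\end{equation}

This is a fold path. Indeed, write $w_{k+1}=w\,e$, with $e$ an edge. The image of $w$ in $S_k$ embeds in $T$, and the geodesic $f_T(e)$ meets the subtree $f_T(w)$ in an initial segment. As $s$ increases, we therefore identify longer and longer initial segments of two paths in $S_k$ that have the same initial point and the same image in $T$. This is a finite sequence of equivariant folds. Since $R_T\to T$ is generated by finitely many orbits of edge identifications, $S_t=T$ for large $t$.

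Each $S_t$ is a simplicial tree with a free action. The image in $S_t$ of any edge of $R$, and of any member of $\I_t$, embeds isometrically in $T$. The tree $S_t$ need not be minimal, but its points of valence one are images of vertices of $R$. So $S_t/F$ has $O(1)$ edges, even after it is subdivided at those images.

When $S_t$ is regarded as a point of $\hX_r$, and in the notation $\vol S_t$, we mean its minimal subtree. We obtain a descending path $\sigma_T$ in $\D_Z$ from $R_T$ to $T$. Changing the parameterization of $f_T$ on the edges only reparameterizes $\sigma_T$.

\subsection{Paths to nearby trees}

\begin{proposition}\label{PropCommon}
Let $T,T'\in\D_Z$, let $\rho\ge\max\{1,d(T,T')\}$, and put $L=\vol T$. There is $\Lambda=e^{O(\rho)}L$ such that either $\vol R_T,\vol R_{T'}\le\Lambda$, or the following holds.

There are descending paths $S_s$ and $S'_s$ in $\D_Z$, for $0\le s\le1$. The first follows $\sigma_T$ from $R_T$ to a point $S$ with $\vol S\le\Lambda$, and continues to a point $M\ge T$. The second follows $\sigma_{T'}$ from $R_{T'}$ to a point $S'$ with $\vol S'\le\Lambda$, and continues to a point $M'\ge T'$. Moreover:
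\begin{enumerate}
\item Each of the graphs $S_s$, $S'_s$ has a finite set of \emph{marked arcs}. Every loop $\gamma$ spends the same length $m_s(\gamma)$ in the marked arcs of the two graphs.
\item The function $m_s(\gamma)$ is continuous and nonincreasing in $s$, and it vanishes if $\A$ carries $\gamma$.
\item There is a proper system $\E\ge\A$ such that $m_1(\gamma)=0$ if $\E$ carries $\gamma$, and $m_1(\gamma)\ge L$ otherwise.
\item $d(M,M')=O(\rho)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $f=f_T$ and $f'=f_{T'}$.

\subparagraph{Step 1: Comparing the two maps.} We show that $f'$ can be parameterized on the edges so that, for some $B=e^{O(\rho)}L$ and all $p,q\in R$,
\begin{equation}\label{EqCompare}
d(f'p,f'q)\le e^\rho d(fp,fq)+B,\qquad d(fp,fq)\le e^\rho d(f'p,f'q)+B.
\end{equation}
Call a distance \emph{negligible} if it is at most $e^{O(\rho)}L$. Choose $e^\rho$-Lipschitz equivariant maps $\phi\from T\to T'$ and $\psi\from T'\to T$. By bounded cancellation, they send the median of three ends to within negligible distance of the median of the same ends. Every point is within negligible distance of a median, so $\psi\phi$ moves points negligibly. Since $\vol Z\le L$, the distance from $\phi f(v)$ to $f'(v)$ is negligible for every vertex $v$ of $R$.

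Let $e$ be an edge of $R$. By bounded cancellation, the path $\phi f|e$ stays within negligible distance of $f'(e)$, and its projection to $f'(e)$ backtracks only negligibly. So it is at negligible distance from a monotone parameterization of $f'(e)$. We use this parameterization for $f'$, and \eqref{EqCompare} follows.

\subparagraph{Step 2: A common edge.} Put $a=2e^\rho(B+L)+2B$, and let $\Lambda$ be a sufficiently large constant multiple of $a$. If the first alternative fails, choose a time $t$ at which the larger of the two volumes along $\sigma_T$ and $\sigma_{T'}$ equals $\Lambda$. Let $S,S'$ be the two quotient trees at this time. The rest of the argument uses the two maps symmetrically, so we may assume that $\vol S=\Lambda$.

The vertices of $R$ and the endpoints of the members of $\I_t$ form $O(1)$ orbits. So the minimal subtree of $S$ contains an arc $I$ of length $2a$ that avoids their images and all branch points of $S$. Any edge or truncated edge of a member of $\I_t$ whose image meets $I$ therefore covers $I$. Let $E$ be the finite set of edges of $R$ that cover $I$. Pick $e_0\in E$, and a point $p_0\in e_0$ over the midpoint of $I$.

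Let $J\subset S$ and $J'\subset S'$ be the arcs of length $L$ in the images of $e_0$, centered at the images of $p_0$. Use bars for images in $T$ and $T'$. By \eqref{EqCompare} and the choice of $a$, the arc $J'$ exists, and we have:
\begin{itemize}
\item[(i)] If $b$ is a subarc of an edge of $R$ and $f(b)\supset\bar I$, then $f'(b)\supset\bar J'$.
\item[(ii)] If $f'(p)\in\bar J'$, then $d(fp,fp_0)<a$.
\end{itemize}
For (i), note that points of $b$ and of $e_0$ over the same endpoint of $\bar I$ have $f'$-images at most $B$ apart. For $e_0$ these images lie on opposite sides of $\bar J'$, at distance greater than $B$ from it.

We claim that for each $y'\in J'$, the set of edges of $R$ whose image contains $y'$ is exactly $E$. The points of $R$ over the midpoint of $I$ are linked to $p_0$ by chains of relations \eqref{EqRelation}. In each link, both of the edges or truncated edges involved cover $I$. By (i) both contain points over $\bar y'$, and these points are linked for $f'$. So every edge of $E$ passes through $y'$.

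Conversely, suppose that $p,q$ lie in a member $w$ of $\I_t$, that $f'(p)=f'(q)=\bar y'$, and that $p$ lies on an edge of $E$. By (ii), $p$ maps into $I$, and so $w$ covers $I$. The image of $w$ in $S$ embeds isometrically in $T$. Hence (ii) shows that $q$ also maps into $I$, and so $q$ lies on an edge of $E$. This proves the claim.

It follows that the interior of $J'$ contains no branch point. The translates of $J'$ are disjoint, as are those of $J$, because no nontrivial element of $F$ preserves the finite set $E$.

\subparagraph{Step 3: The common edge has a common history.} The two sides of $gJ$ partition the vertices of $R$. This partition is determined by $gE$: an edge joins the two parts if and only if it belongs to $gE$. So $gJ'$ gives the same partition, and distinct $g$ give distinct partitions. Identify $J$ with $J'$ by the isometry that respects sides.

An edge $e$ of $R$ crosses $gJ$ exactly when $e\in gE$. The order of these crossings along $e$ is the order of inclusion of the parts that contain the initial vertex of $e$. The same is true for $J'$. We may therefore parameterize $f'$ anew, so that corresponding points of $gJ$ and $gJ'$ have the same preimage in $R$. The tree $S'$ now occurs at some time $t'$. Let $\Sigma\subset R$ be the common preimage of $F\cdot J$ and $F\cdot J'$.

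Consider a time $s\le\min\{t,t'\}$. Two points of a member of $\I_s$ have the same image in $T$ if and only if they have the same image in $S$, and likewise for $T'$ and $S'$. Hence the two equivalence relations at time $s$ preserve $\Sigma$, and they agree on $\Sigma$. At the time $\min\{t,t'\}$ their classes in $\Sigma$ are already the full preimages of points of $F\cdot J$. They do not change again before $S$ and $S'$ are reached. Let the earlier path wait until the other arrives.

Continue from $S$ by folding each component of the complement of the interior of $F\cdot J$ until it embeds in $T$. Call the result $M$, and obtain $M'$ from $S'$ in the same way. These folds do not affect the relations on $\Sigma$. Rescale the common time interval to $[0,1]$, and let the marked arcs be the images of $\Sigma$.

A generic marked point lies on the axis of $\gamma$ if and only if its class meets the axis of $\gamma$ in $R$ an odd number of times. This proves~(1). The folds carry marked arcs isometrically to marked arcs, and unmarked arcs to unmarked arcs, which gives continuity and monotonicity. The subtrees of $\A$ embed in $S$, and they miss $I$ because $\vol Z<2a$. This proves~(2). Collapsing everything but $F\cdot J$ gives a nontrivial free splitting, and its nontrivial vertex groups form the system $\E$ of~(3).

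\subparagraph{Step 4: The endpoints are close.} If $\E$ carries $\gamma$, then $\ell_M(\gamma)=\ell_T(\gamma)$ and $\ell_{M'}(\gamma)=\ell_{T'}(\gamma)$. Otherwise the axis of $\gamma$ crosses the same periodic sequence of translates $g_iJ$ in $M$ and $g_iJ'$ in $M'$. Between consecutive crossings it embeds in $T$, or in $T'$. So up to bounded factors the two lengths are
$$\sum_i\bigl(L+d(fg_ip_0,fg_{i+1}p_0)\bigr)\quad\text{and}\quad\sum_i\bigl(L+d(f'g_ip_0,f'g_{i+1}p_0)\bigr),$$
summed over one period. By \eqref{EqCompare}, corresponding terms agree up to a factor $e^{O(\rho)}$. This proves~(4).
\end{proof}

\section{Filling strips}\label{SectionStrips}

\begin{proposition}\label{PropStrips}
Let $\A$ be proper, and suppose that $\D(\V)$ is shrinkable for every proper $\V>\A$. Then the sets $\D_Z\subset\D(\A)$ are shrinkable, with constants independent of $Z$.
\end{proposition}

Fix a $\lambda$-loop $c$ of length $n$ in $\D_Z$, and take one of its points as the reference tree $R$. If $S\in\D_Z$ and $\eta\ge\sys_\A S$, then $\eta>4\vol Z$, and so \eqref{EqSubgraph} gives
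\begin{equation}\label{EqLarger}
\V_\eta(S)>\A .
\end{equation}

We first dispose of very thin loops. Consider the thresholds $\eta_j=(\kappa e^{2\lambda n})^j\sys_\A R$, for $0\le j\le2r$. If $\eta_{2r}<\vol R/3r$, then two consecutive systems $\V_{\eta_j}(R)$ equal one proper system $\V>\A$. By Lemma~\ref{LemmaThin}(3) the whole loop lies in $\D(\V)$, and we are done.

So we may assume that $\vol R\le e^{O(n)}\sys_\A R$. For $T$ on $c$, the estimate \eqref{EqCompare} for the pair $R,T$ gives $\vol R_T\le e^{O(n)}\vol R$. By Lemma~\ref{LemmaPotential}(3), every $S$ with $R_T\ge S\ge T$ is within distance $O(n)$ of $R$. In particular the paths of Section~\ref{SectionOrdered} have length $O(n)$.

Let $\rho$ be an integer with $1\le\rho\le n$, to be chosen later. We use two kinds of auxiliary $O(1)$-loops, always within distance $O(n)$ of $R$.
\begin{description}
\item[Small loops] have length $O(\rho)$.
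\item[Thin loops] have length $O(n)$ and lie in $\D(\V)$ for some proper $\V>\A$.
\end{description}
Let $T,T'$ be the ends of a subpath of $c$ of length at most $\rho$, and put $L=\vol T$. A \emph{strip} over this subpath is a loop made of the subpath, the paths $\sigma_T$ and $\sigma_{T'}$, and a path of length $O(n)$ in $\Delta$ from $R_T$ to $R_{T'}$. Apply Proposition~\ref{PropCommon} to $T,T'$, with $\lambda\rho$ in place of $\rho$. In its second alternative, we join $M$ to $M'$ by a $1$-path of length $O(\rho)$, and cut the strip along the path through $S,M,M',S'$. All reductions in the next two lemmas have mesh $O(1)$ and lie within distance $O(n)$ of $R$.

\subsection{The part with common edges}

\begin{lemma}\label{LemmaLower}
In the second alternative of Proposition~\ref{PropCommon}, there is a path $\beta$ of length $O(n)$ in $\Delta$, from $R_T$ to $R_{T'}$, with the following property. The loop made of $\beta$, the paths $S_s$ and $S'_s$, and the path from $M$ to $M'$ reduces with area $O(n^2)$ to $O(1)$ thin loops and one small loop.
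\end{lemma}

\begin{proof}
In this proof a superscript $v$ means that the marked arcs are stretched by $e^v$. So $S_s^v$ has length function $\ell_{S_s}+(e^v-1)m_s$. Choose $\eta_0=e^{O(n)}L$ larger than the volumes of all the $S_s,S'_s$, and larger than the length in either graph of any candidate of the other. Put $\eta_j=\kappa^j\eta_0$, and choose an integer $u=O(n)$ with $e^uL>\eta_{2r}$.

For each integer $0\le v\le u$, the path $s\mapsto S_s^v$ is descending and has length $O(n)$. Consecutive paths are within distance $1$ at equal times. So a grid of area $O(n^2)$ moves the path $S_s$ to the path $S_s^u$, and another moves $S'_s$ to $S'^u_s$. It remains to treat the region between the stretched paths.

Let $\U_j(s)$ be the smallest system that carries all $\gamma$ with $e^um_s(\gamma)\le\eta_j$. These systems are nondecreasing in $j$ and $s$, and $\A\le\U_j(s)\le\E$. Suppose that $\U_j(s)=\U_{j+1}(s)=\V$. There are two cases.

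\emph{If $\V>\A$, then both stretched trees lie in $\D(\V)$.} In $S_s^u$, the union of the loops that define $\U_j(s)$ has edges of length at most $\eta_j+\eta_0$. Its volume is thus at most $6r\eta_j$. By \eqref{EqSubgraph},
$$\U_j(s)\le\V_{24r\eta_j}(S_s^u)\le\V_{\eta_{j+1}}(S_s^u)\le\U_{j+1}(s).$$
Lemma~\ref{LemmaThin}(3) gives $\sys_\V S_s^u\ge16\vol(S_s^u|\V)$. The same holds for $S'^u_s$.

\emph{If $\V=\A$, then $d(S_s^u,S'^u_s)\le\log2$.} A candidate $\gamma$ of $S_s^u$ that is carried by $\A$ has the same length in both trees. Any other candidate has $e^um_s(\gamma)>\eta_0$, and so
$$\ell_{S'^u_s}(\gamma)\le e^um_s(\gamma)+\ell_{S'_s}(\gamma)\le2e^um_s(\gamma)\le2\ell_{S_s^u}(\gamma).$$
The same holds with the two trees exchanged.

Both conclusions pass to limits in $s$. By Lemma~\ref{LemmaIntervals} we can cut $[0,1]$ into $O(1)$ closed intervals, each labelled by a system $\V$, on which the corresponding conclusion holds. We arrange that the last interval, possibly degenerate, is labelled $\E$.

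At each interior cut point we join the two stretched trees by a rung. If one of the adjacent labels is $\A$, the rung is a single step. Otherwise Lemma~\ref{LemmaPath} gives a rung of length $O(n)$ in the thin parts of both labels.

At $s=0$ use a single step if the label is $\A$. Otherwise use the linear segment in $\Delta$. It stays in $\D(\V)$, since $\vol(\cdot|\V)$ is linear on $\Delta$ and $\sys_\V$ is concave. Sampling its parameter geometrically near both ends gives a $1$-path of length $O(n)$. Let $\beta$ consist of this rung and the two stretching paths at $s=0$.

At $s=1$ recall that $\vol M,\vol M'\le e^{O(\rho)}L$ and $d(M,M')=O(\rho)$. We choose $u_0=O(\rho)$, and we may suppose that $u$ was taken larger than $u_0$. If $\E>\A$, choose it so that $M^v,M'^v\in\D(\E)$ for $v\ge u_0$. Join $M^{u_0}$ to $M'^{u_0}$ in $\D(\E)$ by a path of length $O(\rho)$. The last rung is this path, extended by the two stretching paths from $u_0$ to $u$. If $\E=\A$, the candidate argument above gives $u_0$ such that $d(M^v,M'^v)\le\log2$ for $v\ge u_0$. The last rung is then a single step, and a strip of area $O(n)$ moves it from level $u$ to level $u_0$. In both cases a small loop through $M,M^{u_0},M'^{u_0},M'$ is left over.

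Finally, the region between consecutive rungs is a strip of area $O(n)$ if its label is $\A$. Otherwise its boundary is a thin loop.
\end{proof}

\subsection{The part near the endpoints}

The rest of the strip need not be short. Its volumes are nearly constant, but a proper subgraph may shrink by an enormous factor along it.

\begin{lemma}\label{LemmaUpper}
Let $c'$ be an $O(1)$-loop through $T$ of length $O(n)$. Suppose that $c'$ is a concatenation of $O(1)$ paths, each of one of two kinds:
\begin{itemize}
\item a path of length $O(\rho)$;
\item a descending path in $\D_Z$, traversed in either direction, whose points $P$ satisfy $\vol P\le e^{O(\rho)}L$ and $\ell_P\ge e^{-O(\rho)}\ell_T$.
\end{itemize}
Then $c'$ reduces with area $O(n)$ to $O(1)$ thin loops and $O(1)$ small loops.
\end{lemma}

\begin{proof}
The system $\V^*=\V_{L/4r}(T)$ is proper. Choose $\eta_0=e^{-O(\rho)}L$ so small that, with $\eta_j=\kappa^j\eta_0$, we have $\eta_{2r}\le L$ and $\V_{\eta_{2r}}(P)\le\V^*$ for every point $P$ of the descending paths.

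On each descending path, the points with $\sys_\A P\le\eta_0$ form a terminal subpath, possibly empty. The complementary initial subpath has length $O(\rho)$, by Lemma~\ref{LemmaPotential}(2,3). If all the terminal subpaths are empty, then $c'$ is small.

Otherwise apply Lemma~\ref{LemmaIntervals} to the systems $\V_{\eta_j}(P)$ along the terminal subpaths. By \eqref{EqLarger} and Lemma~\ref{LemmaThin}(3), these subpaths are cut into $O(1)$ pieces. Each piece lies in some $\D(\V)$ with $\A<\V\le\V^*$, and along it
\begin{equation}\label{EqPiece}
\sys_\V P\ge\eta_0,\qquad\vol(P|\V)\le L.
\end{equation}
The rest of $c'$ consists of $O(1)$ arcs of length $O(\rho)$.

\subparagraph{Pushing the short arcs into thin parts.} Let such an arc join $P_1\in\D(\V_1)$ to $P_2\in\D(\V_2)$, where $\V_1,\V_2$ are the systems of the adjacent pieces. Let $\W$ be the smallest system with $\V_1,\V_2\le\W$. Then $\W\le\V^*$, so $\W$ is proper.

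The images of $P_i|\V_1$ and $P_i|\V_2$ cover the graph $P_i|\W$, since otherwise their union would define a smaller system. Thus $\vol(P_i|\W)\le e^{O(\rho)}L$. Apply Lemma~\ref{LemmaRealize} to $P_i$ and $\W$, obtaining $Q_i$. Since $Q_i\ge P_i$ and $Q_i|\W=P_i|\W$, we have $Q_i\in\D(\V_i)\cap\D(\W)$. By \eqref{EqPiece}, $\sys_\W P_i\ge\eta_0$. So Lemma~\ref{LemmaPotential}(3) gives $d(P_i,Q_i)=O(\rho)$.

By Lemma~\ref{LemmaPath} we can join $P_1$ to $Q_1$ in $\D(\V_1)$, then $Q_1$ to $Q_2$ in $\D(\W)$, and then $Q_2$ to $P_2$ in $\D(\V_2)$, with total length $O(\rho)$. Replacing the arc by this path splits off one small loop.

\subparagraph{Coning off.} The loop now consists of $O(1)$ paths. The $i$th runs from a point $P_{i-1}$ to a point $P_i$ in a thin part $\D(\V_i)$, where $\A<\V_i\le\V^*$. Each $P_i$ is within distance $O(n)$ of $T$. Hence $\vol P_i$ and $\vol(P_i|\V^*)$ are at most $e^{O(n)}L$, while $\sys_{\V^*}P_i\ge e^{-O(n)}L$. Here we use $\vol(T|\V^*)\le L$. To justify this last bound, enlarge $\V^*$ if necessary to the proper system defined by the union of the loops in $T$ of length at most $L/4r$.

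Lemmas~\ref{LemmaRealize} and~\ref{LemmaPotential}(3) give a point
$$Q_i\in\D(\V_i)\cap\D(\V_{i+1})\cap\D(\V^*),\qquad d(P_i,Q_i)=O(n).$$
By Lemma~\ref{LemmaPath}, join $P_i$ to $Q_i$ in $\D(\V_i)\cap\D(\V_{i+1})$, and join $Q_{i-1}$ to $Q_i$ in $\D(\V_i)\cap\D(\V^*)$. This cuts the loop into one thin loop in each $\D(\V_i)$ and one thin loop in $\D(\V^*)$.
\end{proof}

\subsection{Adding up the holes}

\begin{proof}[Proof of Proposition \ref{PropStrips}]
Over each subpath of $c$ of length at most $\rho$, there is a strip that reduces with area $O(n^2)$ to $O(1)$ thin loops and $O(1)$ small loops. In the second alternative of Proposition~\ref{PropCommon}, this follows from Lemma~\ref{LemmaLower}, and from Lemma~\ref{LemmaUpper} applied to the loop through $T,S,M,M',S',T'$. In the first alternative, let $R^+\in\Delta\cap\D_Z$ give each edge the larger of its lengths in $R_T$ and $R_{T'}$. Close up the strip with the descending segments from $R^+$ to $R_T$ and to $R_{T'}$. Then Lemma~\ref{LemmaUpper} applies to the whole strip.

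Let $0<\delta<1$. If $n\le1/\delta$, then $c$ is filled trivially once the mesh is at least $\lambda/\delta$. Otherwise put $\rho=\lceil\delta n\rceil$, and cut $c$ into $O(1/\delta)$ subpaths of length at most $\rho$. The path $\sigma_T$ depends only on $T$, so the strips over adjacent subpaths share a side. Together they form an annulus between $c$ and a loop of length $O(n/\delta)$ in $\Delta$. Lemma~\ref{LemmaCone} fills the latter loop.

Thus $c$ reduces with area $O(n^2/\delta)$ to $O(1/\delta)$ small loops and $O(1/\delta)$ thin loops. By Lemma~\ref{LemmaPotential}(2) we may take the small loops to be $1$-loops. The sum of the squares of their lengths is $O(\delta^{-1}\rho^2)=O(\delta n^2)$.

Reduce each thin loop by the hypothesis, with parameter $\delta^2$. The squared lengths of the resulting holes also sum to $O(\delta n^2)$. The implied constants do not depend on $\delta$, so we can choose $\delta$ to make the total at most $\epsilon n^2$. The area, the mesh and the radius of the reduction are then at most $Cn^2$, $C$ and $Cn$, where $C$ depends only on $r$, $\lambda$ and $\epsilon$.
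\end{proof}

\begin{thebibliography}{BFH00}

\bibitem[AK11]{AK} Y.~Algom-Kfir, \emph{Strongly contracting geodesics in outer space}, Geom. Topol. \textbf{15} (2011).

\bibitem[AB12]{AB} Y.~Algom-Kfir and M.~Bestvina, \emph{Asymmetry of outer space}, Geom. Dedicata \textbf{156} (2012).

\bibitem[BFH97]{BFH1} M.~Bestvina, M.~Feighn, and M.~Handel, \emph{Laminations, trees, and irreducible automorphisms of free groups}, Geom. Funct. Anal. \textbf{7} (1997).

\bibitem[BFH00]{BFH2} M.~Bestvina, M.~Feighn, and M.~Handel, \emph{The Tits alternative for $\Out(F_n)$ I: Dynamics of exponentially-growing automorphisms}, Ann. of Math. \textbf{151} (2000).

\bibitem[Bow16]{Bow} B.~Bowditch, \emph{Large-scale rank and rigidity of the Teichm\"uller metric}, J. Topol. \textbf{9} (2016).

\bibitem[BV95]{BV1} M.~Bridson and K.~Vogtmann, \emph{On the geometry of the automorphism group of a free group}, Bull. London Math. Soc. \textbf{27} (1995).

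\bibitem[BV12]{BV2} M.~Bridson and K.~Vogtmann, \emph{The Dehn functions of $\Out(F_n)$ and $\mathrm{Aut}(F_n)$}, Ann. Inst. Fourier \textbf{62} (2012).

\bibitem[FM11]{FM} S.~Francaviglia and A.~Martino, \emph{Metric properties of outer space}, Publ. Mat. \textbf{55} (2011).

\bibitem[HM11]{HM} M.~Handel and L.~Mosher, \emph{Axes in outer space}, Mem. Amer. Math. Soc. \textbf{213} (2011).

\bibitem[HM13]{HM2} M.~Handel and L.~Mosher, \emph{Lipschitz retraction and distortion for subgroups of $\Out(F_n)$}, Geom. Topol. \textbf{17} (2013).

\bibitem[Hat95]{Hat} A.~Hatcher, \emph{Homological stability for automorphism groups of free groups}, Comment. Math. Helv. \textbf{70} (1995).

\bibitem[HV96]{HV} A.~Hatcher and K.~Vogtmann, \emph{Isoperimetric inequalities for automorphism groups of free groups}, Pacific J. Math. \textbf{173} (1996).

\bibitem[LP97]{LP} G.~Levitt and F.~Paulin, \emph{Geometric group actions on trees}, Amer. J. Math. \textbf{119} (1997).

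\bibitem[Mos95]{Mos} L.~Mosher, \emph{Mapping class groups are automatic}, Ann. of Math. \textbf{142} (1995).

\bibitem[Pud14]{Pud} D.~Puder, \emph{Primitive words, free factors and measure preservation}, Israel J. Math. \textbf{201} (2014).

\bibitem[Sta83]{Sta} J.~Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983).

\bibitem[You13]{You} R.~Young, \emph{The Dehn function of $\mathrm{SL}(n;\Z)$}, Ann. of Math. \textbf{177} (2013).

\end{thebibliography}

\end{document}
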